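\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}{\sc Lemma}[section]
\newtheorem{proposition}{\sc Proposition}[section]
\newtheorem{remark}{\sc Remark}
\newtheorem{definition}{\sc Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sE}{\mathsf E}\newcommand{\sR}{\mathsf R}
\newcommand{\sP}{\mathsf P}\newcommand{\sA}{\mathsf A}
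\newcommand{\sa}{\mathsf a}\newcommand{\sm}{\mathsf m}
\newcommand{\vt}{\vartheta}\newcommand{\ve}{\varepsilon}

\title[The Cox--Voinov law for a spreading drop]
{Global solvability and the Cox--Voinov law for a viscous drop spreading under surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a planar drop of Stokes fluid which moves on a flat wall under surface tension, with Navier slip of length $\lambda$ and a linear friction law at the contact points. The Young angle and the initial apparent contact angle are any two numbers in $(0,\pi)$. For small $\lambda$ and well-prepared data, we prove that a solution exists for all time and converges to equilibrium. It obeys the Cox--Voinov law with an error $O(1/|\log\lambda|)$, uniformly in time and in the distance from the contact points. The proof uses energy estimates in bipolar coordinates. When the Cox--Voinov function of the angle is taken as the unknown, the problem becomes a small perturbation of a linear parabolic equation, uniformly in $\lambda$.
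\end{abstract}

\tableofcontents

\section{Introduction}
This paper treats the motion, over long times and far from equilibrium, of a viscous drop whose free surface meets a solid wall. At time $t$ the drop fills a region $\Omega(t)\subset\{x_2>0\}\subset\R^2$ of unit area, bounded by a segment $\Sigma(t)=(x_-(t),x_+(t))\times\{0\}$ and a curve $\Gamma(t)$. With viscosity and surface tension scaled to one, the velocity $u$ and the pressure $p$ solve
\begin{subequations}\label{stokes}
\begin{alignat}{2}
-\triangle u+\nabla p&=0,\qquad \operatorname{div}u=0 &\quad&\text{in }\Omega(t),\\
\Def u\,\mathbf n-p\,\mathbf n&=-\kappa\,\mathbf n,\qquad V=u\cdot\mathbf n&&\text{on }\Gamma(t),\\
u_2&=0,\qquad u_1=\lambda\,\partial_2u_1&&\text{on }\Sigma(t),\\
\mu U_\pm&=\cos\theta_e-\cos\theta_\pm,&& U_\pm:=\pm\dot x_\pm .\label{stokes.d}
\end{alignat}
\end{subequations}
Here $\Def u=\nabla u+\nabla u^T$, and $\mathbf n$, $\kappa$, $V$ are the outer normal, curvature and normal speed of $\Gamma(t)$. The angles of the drop at $x_\pm$ are $\theta_\pm$, the Young angle is $\theta_e\in(0,\pi)$, and $\lambda>0$ is the slip length. Condition (\ref{stokes.d}), with a friction coefficient $\mu>0$, is the law of Ren and E \cite{RE}.

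Huh and Scriven \cite{HS} observed that for $\lambda=0$ a moving contact point would dissipate energy at an infinite rate. By formal asymptotics, Voinov \cite{Vo}, Hocking and Rivers \cite{HR} and Cox \cite{Cox} predicted what happens when $\lambda$ is small. The drop should stay close to a circular cap, whose {\it apparent angle} $\theta$ determines the speed of the contact points through
\begin{equation}\label{cox}
U_\pm\log\frac1\lambda\approx G(\theta):=\int_{\theta_e}^{\theta}\frac{N(\varphi)}{\sin\varphi}\,d\varphi,
\qquad N(\varphi):=\frac{\varphi-\sin\varphi\cos\varphi}{2}.
\end{equation}
This is the Cox--Voinov law, the basic quantitative statement in the theory of wetting.

For a free surface which does not touch a wall, the solvability theory goes back to Beale \cite{Be} and Solonnikov \cite{So}. Coutand and Shkoller \cite{CS} based the local theory on energy estimates for the time derivative of the solution. With contact points, Guo and Tice \cite{GT1,GT2} proved the stability of equilibria in a vessel, and Tice and Wu \cite{TW} and Yang \cite{Ya} did so for drops; see \cite{GTY} for three dimensions. Gnann, Kn\"upfer, Lam, Masmoudi and Sauer \cite{GKLMS} proved local well-posedness for a small fixed contact angle. In these works the slip length is fixed and the data are small, so (\ref{cox}) is not visible. The published rigorous results on (\ref{cox}) that we know concern the thin-film approximation: the spreading rates of Giacomelli and Otto \cite{GO}, the traveling waves of \cite{GGO,GW}, and the quasi-static limit of Delgadino and Mellet \cite{DM}.

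We prove (\ref{cox}) for the time-dependent problem (\ref{stokes}), for all angles, and with no assumption on the solution after the initial time. The main task is to show that a solution exists while its shape changes by an amount of order one. This takes a time of order $L:=\log(1/\lambda)$, during which the slope of $\Gamma$ varies over all length scales between $\lambda$ and $1$.

As in \cite{CS}, we estimate the time derivative of the solution in the energy space and recover spatial regularity from the elliptic equations. The new difficulty is that a change of slope alters the friction at each of $L$ length scales. Although the speed is only $O(1/L)$, the total effect has the size of the principal part of the equation. We remove it by using $G$ of the angle as the unknown and a matching weight in the test function. The remaining nonlinear terms have a small Lipschitz constant on a convex set, and after truncation they leave a monotone parabolic equation.

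\section{The basic energy law}
Let $E=|\Gamma|-|\Sigma|\cos\theta_e$. Smooth solutions of (\ref{stokes}) satisfy
\begin{equation}\label{energy}
\frac{dE}{dt}=-\frac12\int_\Omega|\Def u|^2-\frac1\lambda\int_\Sigma u_1^2-\mu(U_+^2+U_-^2).
\end{equation}
A wedge of angle $\theta$ sliding at speed $U$ dissipates $U^2\sin^2\theta/N(\theta)$ per unit of logarithmic distance from its tip. Slip cuts this off at distance $\lambda$, so the right-hand side of (\ref{energy}) is of order $LU^2$. The left-hand side is of order $U$, which explains the time scale $L$. Since the dissipation depends on the angle at every scale, the energy law alone does not determine the speed.

\section{Bipolar formulation of the problem}
Put $a=(x_+-x_-)/2$ and $b=(x_++x_-)/2$. The map
$$z=x_1+ix_2=b+a\tanh(\sigma/2),\qquad\sigma=s+i\varphi,$$
takes $\R\times(0,\pi)$ conformally onto the upper half-plane, with $|z_\sigma|=a/(\cosh s+\cos\varphi)$ and $x_2=|z_\sigma|\sin\varphi$. The line $\varphi=\theta$ becomes the circular arc which meets the wall at $x_\pm$ with angle $\theta$. The distance to the nearer contact point is comparable to $e^{-|s|}$. We look for
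$$\Omega(t)=\{0<\varphi<\vt(t,s)\},\qquad \theta_\pm=\vt(t,\pm\infty).$$
Primes denote $\partial_s$, except that $G'(\vt)=N(\vt)/\sin\vt$. Set
$$J=\cosh s+\cos\vt,\qquad w=\frac{\vt'}{\sqrt{1+\vt'^2}}.$$
The length of $\Gamma$ is $a\sP(\vt)$ and the area of $\Omega$ is $a^2\sA(\vt)$, where
$$\sP(\vt)=\int_\R\frac{\sqrt{1+\vt'^2}}{J}\,ds,\qquad
\sA(\vt)=\int_\R\int_0^{\vt}\frac{d\varphi\,ds}{(\cosh s+\cos\varphi)^2}.$$
Thus $a=\sA(\vt)^{-1/2}$. For a cap of angle $\theta$ this is the decreasing function $\sa(\theta)=\sin\theta/\sqrt{2N(\theta)}$. The transformation rule for curvature, followed by one differentiation, gives
\begin{equation}\label{curv}
a\kappa=-Jw'+w\sinh s+\frac{\sin\vt}{\sqrt{1+\vt'^2}},\qquad (a\kappa)'=J\,(w-w'').
\end{equation}

Write $u=(\partial_2\psi,-\partial_1\psi)$ with $\psi=0$ on $\Sigma$, and, following Jeffery \cite{Je}, put $\psi=|z_\sigma|\Psi$. The Schwarzian derivative of $\tanh(\sigma/2)$ is $-1/2$, so $\psi_{zz}=|z_\sigma|z_\sigma^{-2}(\Psi_{\sigma\sigma}-\Psi/4)$. Since $\frac12|\Def u|^2=16|\psi_{zz}|^2$, the viscous and wall dissipation is $\cB(\Psi,\Psi)$, where
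\begin{gather*}
\cB(\Psi,\tilde\Psi)=\int_\R\int_0^{\vt}\cL\Psi\cdot\cL\tilde\Psi\,d\varphi\,ds
+\int_\R\beta\,\Psi_\varphi\tilde\Psi_\varphi\big|_{\varphi=0}\,ds,\\
\cL\Psi=(\Psi_{ss}-\Psi_{\varphi\varphi}-\Psi,\ 2\Psi_{s\varphi}),\qquad
\beta=\frac{a}{\lambda(1+\cosh s)}.
\end{gather*}
Note that $\beta$ is comparable to $e^{L-|s|}$ and that $\cL\sin\varphi=0$.

Define $v$ by $\Psi(s,\vt(s))=v(s)\sin\vt(s)$, so that $v=\psi/x_2$ on $\Gamma$. The flux of $u$ through $\Gamma$ is $-d\psi$, and the condition $V=u\cdot\mathbf n$ becomes
$$a\vt_t+\dot a\,(\cosh s\sin\vt-\vt'\sinh s\cos\vt)=-J^2\big(J^{-1}(v-\dot b)\sin\vt\big)'.$$
For $U=(U_+,U_-)$, set $\bar U=(U_++U_-)/2$ and split
$$v=\xi_U+r,\qquad \xi_U=\tfrac12(U_+-U_-)+\bar U\tanh s .$$
Using (\ref{curv}) in the weak form of the Stokes equations, we can write (\ref{stokes}) as
\begin{subequations}\label{bip}
\begin{align}
\cB(\Psi,\tilde\Psi)&=-\int_\R(w-w'')\,\tilde\Psi(s,\vt(s))\,ds,\label{bip.a}\\
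a\vt_t&=-J^2(J^{-1}r\sin\vt)'-\bar Uk,\label{bip.b}\\
\mu U_\pm&=\cos\theta_e-\cos\vt(\pm\infty),\label{bip.c}
\end{align}
\end{subequations}
where
$$k=\sin\vt\,(2\sech s+\cos\vt\sech^2s)+\vt'\tanh s .$$
In (\ref{bip.a}), $\Psi$ vanishes on the wall and has finite dissipation, and $\tilde\Psi$ is any smooth function which vanishes on the wall and for large $|s|$. The pressure is recovered as a Lagrange multiplier.

If $\phi$ denotes the right-hand side of (\ref{bip.b}), the first variations of area and length read
\begin{equation}\label{var}
d\sA\,\phi=-2\bar U\sA,\qquad
\bar U\sP+d\sP\,\phi=\int_\R(w-w'')\,v\sin\vt\,ds+\sum_\pm U_\pm\cos\vt(\pm\infty).
\end{equation}
These identities are classical for smooth, compactly supported $\vt'$ and $r$. They extend by approximation to the exponentially decaying functions used below. The first shows that (\ref{bip}), with $a=\sA^{-1/2}$, implies $\dot a=\bar U$; we then define $b$ by $\dot b=(U_+-U_-)/2$. The second gives (\ref{energy}).

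\section{Notation and preliminaries}
Let $\theta_0\in(0,\pi)$ be the initial apparent angle. Fix a compact interval $I\subset(0,\pi)$ with $\theta_0$ and $\theta_e$ in its interior, and a slightly larger one $I'$. The constants $C,c>0$ depend only on $I$, $I'$, $\theta_e$ and $\mu$. They do not depend on $\lambda$, on $t$, or on the parameters $K$ and $A$ below. We always take $L$ large.

Fix an even function $\zeta\ge0$ in $C_c^\infty(-1,1)$ with $\zeta(0)>0$ and $\int\zeta=1$. For integers $j$ we use the local norms
$$[f]_{j,s}=\|\zeta(\cdot-s)f\|_{W^{3/4+j,4}(\R)},\qquad |f|_{j,s}=\|\zeta(\cdot-s)f\|_{H^{1/2+j}(\R)},$$
and omit $j$ when it is zero. In a local inequality at $s$, the right-hand side may be replaced by its supremum over a bounded neighborhood of $s$; this is harmless for all our weights. We have $H^1(\R)\subset W^{3/4,4}(\R)\subset C^{1/2}(\R)$, smooth functions act on $W^{3/4,4}$, and
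\begin{equation}\label{prod}
\begin{gathered}
{}[fg]_{j,s}\le C[f]_s[g]_{j,s},\quad |fg|_{j,s}\le C[f]_s|g|_{j,s}\quad(j=0,-1),\\
|fg|_{-1,s}\le C|f|_s[g]_{-1,s}.
\end{gathered}
\end{equation}
These rules follow by traces and duality from the local inclusions $W^{1,4}\cdot W^{1,q}\subset W^{1,q}$ $(1<q\le4)$ and $H^1\cdot H^1\subset W^{1,4/3}$ in the plane.

With an exponent $\gamma\in(0,1/4]$, to be fixed in Lemma \ref{reg}, define
$$\omega(s)=e^{-\gamma(|s|-L)_+},\qquad \omega_0(s)=e^{-\gamma|s|}+e^{-\gamma||s|-L|}.$$
Then $\omega_0\le2\omega$, $\int\omega_0\le C$ and $\int\omega\le CL$. Let $\chi$ be a smooth cutoff, equal to $1$ for $|s|\le L$ and to $0$ for $|s|\ge L+1$, with derivatives bounded independently of $L$.

We need three Hilbert spaces of functions on $\R$, with norms
\begin{align*}
\|Y\|_\cH^2&=\int_\R(Y^2+Y'^2)\sech s\,ds,\qquad
\|v\|_\cQ^2=\|v'\|_{H^{1/2}}^2+\|v\|_{L^2(-L,L)}^2,\\
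\|Y\|_\cV^2&=\|Y'\|_{H^{1/2}}^2+Y(0)^2+\sum_\pm\Big(Y_\pm^2+\|Y-Y_\pm\|^2_{L^2(\pm s>L)}\Big).
\end{align*}
Here $Y_\pm=Y(\pm\infty)$. Functions with $Y'\in C_c^\infty$ are dense in $\cV$ and in $\cH$. We write $\Lambda Y=(1-\partial_s^2)Y'$ and $\|f\|_\omega=\sup_s\big([f]_s+[f']_s/\omega(s)\big)$.

\begin{lemma}\label{spaces}
(i) $C_c^\infty$ is dense in $\cQ$, and $\|\omega^{1/2}|v|_{1,s}\|_{L^2}\le C\|v\|_\cQ$. Consequently
$$\|f\|_{\cQ^*}\le C\big\|\omega^{-1/2}|f|_{-2,s}\big\|_{L^2},\qquad \|fv\|_\cQ\le C\|f\|_\omega\|v\|_\cQ .$$
(ii) $|Y|_{1,s}\le C(1+|s|)^{1/2}\|Y\|_\cV$, and $\|Y\|_\cH+\|Y'\|_{\cQ^*}\le C\|Y\|_\cV$.

\noindent(iii) $\|\Lambda Y\|_{\cQ^*}$ is comparable to $\|Y'\|_{H^{1/2}}+\sum_\pm\|Y-Y_\pm\|_{L^2(\pm s>L)}$.

\noindent(iv) $\|\xi_U\|_\cQ\le C\sqrt L\,|U|$, and $\langle\Lambda Y,\xi_U\rangle=\sum_\pm U_\pm Y_\pm+O(|U|\|Y\|_\cH)$.
\end{lemma}
\begin{proof}
Part (i) follows from Hardy's inequality on $|s|>L$; the cutoffs $v(s)\zeta(s/R)/\zeta(0)$ converge to $v$ as $R\to\infty$. The first two bounds in (ii) follow from the Cauchy--Schwarz inequality. For $v\in C_c^\infty$,
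$$\int Y'v=\int Y'\chi v-\sum_\pm\int_{\pm s>0}(Y-Y_\pm)\big((1-\chi)v\big)',$$
which gives the last bound in (ii) and the upper bound in (iii). Since $H^{3/2}\subset\cQ$, we have $\|Y'\|_{H^{1/2}}\le C\|\Lambda Y\|_{\cQ^*}$. Now let $v=0$ for $s\le L$ and $v'=(1-\chi)(Y-Y_+)$ for $s>L$. Then
$$\langle\Lambda Y,v\rangle=-\int_L^\infty(1-\chi)(Y-Y_+)^2-\int Y'v'',$$
and $\|v\|_\cQ+\|v''\|_{L^2}\le C(\|Y-Y_+\|_{L^2(s>L)}+\|Y'\|_{L^2})$. This and the same argument at $-\infty$ complete (iii). Part (iv) is an integration by parts, as $\xi_U(\pm\infty)=\pm U_\pm$.
\end{proof}

The next lemma is the form in which (\ref{cox}) will appear.

\begin{lemma}\label{integrate}
Let $Y\in\cV$ satisfy $\Lambda Y=-\chi\xi_U+f$, where $[f]_{-2,s}\le\alpha\omega_0+\alpha'\omega$, and let $|Y_\pm|\le C(|U|+\alpha)$. Then $[Y']_s\le C(|U|+\alpha+\alpha')\omega(s)$, and
$$|LU_\pm-Y(0)|+\big|Y(s)-Y(0)(1-|s|/L)_+\big|\le C(|U|+\alpha+\alpha'L).$$
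\end{lemma}
\begin{proof}
We have $Y'=\frac12e^{-|\cdot|}*(f-\chi\xi_U)$. This convolution gains two derivatives and preserves both weights. The first bound follows, and
$$Y'=-U_+1_{(0,L)}+U_-1_{(-L,0)}+O\big((|U|+\alpha)\omega_0+\alpha'\omega\big).$$
Integrate from $0$ to $s$, and from $0$ to $\pm\infty$.
\end{proof}

\section{The main theorem}
Let $\bar\theta(T)$ solve the Cox--Voinov equation
\begin{equation}\label{ode}
\frac{d}{dT}\,\sa(\bar\theta)=G(\bar\theta),\qquad\bar\theta(0)=\theta_0 .
\end{equation}
It tends monotonically to $\theta_e$.

\begin{definition}\label{prepared}
A shape $\vt_0$ is {\it $K$-prepared} if, for all $s$,
$$[\vt_0']_s\le\frac KL\,\omega(s),\qquad\big|G(\vt_0(s))-G(\theta_0)(1-|s|/L)_+\big|\le\frac KL,$$
and if the initial value of $\vt_t$, computed from (\ref{bip}), has norm at most $K/L$ in $\cH$.
\end{definition}

\begin{theorem}\label{main}
Let $\theta_e,\theta_0\in(0,\pi)$ and $\mu>0$. There is $K_0$ such that for each $K\ge K_0$ there are $\lambda_0>0$ and $C_K$ with the following properties. For $0<\lambda<\lambda_0$ there exist $K$-prepared shapes; let $\vt_0$ be any one of them.

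{\it Existence.} Problem (\ref{bip}) has a solution on $[0,\infty)$ with $\vt(0)=\vt_0$, with $\partial_tG(\vt)\in L^2_{\rm loc}([0,\infty);\cV)$, and with
\begin{equation}\label{m1}
[\vt'(t)]_s\le\frac{C_K}L\,\omega(s),\qquad\|\vt_t(t)\|_\cH\le\frac{C_K}L .
\end{equation}

{\it The Cox--Voinov law.} For all $t\ge0$ and $s\in\R$,
\begin{gather}
\big|a(t)-\sa(\bar\theta(t/L))\big|+\big|LU_\pm(t)-G(\bar\theta(t/L))\big|\le\frac{C_K}L,\label{m2}\\
\big|G(\vt(t,s))-G(\bar\theta(t/L))\,(1-|s|/L)_+\big|\le\frac{C_K}L .\label{m3}
\end{gather}

{\it Uniqueness.} No other solution with these data satisfies (\ref{m1})--(\ref{m3}).

{\it Convergence.} As $t\to\infty$, the points $x_\pm(t)$ converge and $\vt(t,\cdot)\to\theta_e$ uniformly, at an exponential rate.
\end{theorem}

\begin{remark}
By (\ref{m2}) and (\ref{m3}), at distance $d$ from $x_\pm$, with $\lambda\le d\le a$,
$$G(\vt)=U_\pm\log(d/\lambda)+O(1/L).$$
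The error has the order of the next term in the formal expansion \cite{Cox}, which depends on the slip model. The limit does not depend on $\mu$. Both spreading $(\theta_0>\theta_e)$ and retraction $(\theta_0<\theta_e)$ are covered, and no symmetry is assumed.
\end{remark}

\begin{remark}
On a bounded time interval the contact points move by $O(1/L)$, however far $\theta_0$ is from $\theta_e$. This is a quantitative form of the paradox of \cite{HS}: the contact points are pinned in the no-slip limit.
\end{remark}

\begin{remark}
Definition \ref{prepared} excludes a fast initial layer at small scales. Section \ref{data} constructs a family of such data indexed by a ball of $\cH$. We do not treat unprepared data, the case $\mu=0$, fluid inertia, or three dimensions.
\end{remark}

\section{The basic linear problem}
In this section and the next, $\vt$ is a fixed shape with
\begin{equation}\label{hyp}
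\vt(\R)\subset I',\qquad[\vt']_s\le\eta\,\omega(s),
\end{equation}
where $\eta$ is small, and $a=\sA(\vt)^{-1/2}$. Given $v$, we seek the function $\Psi^v$ of finite dissipation such that
\begin{equation}\label{linear}
\Psi^v|_{\varphi=0}=0,\qquad\Psi^v|_{\varphi=\vt}=v\sin\vt,\qquad\cB(\Psi^v,\tilde\Psi)=0
\end{equation}
for all $\tilde\Psi$ of finite dissipation which vanish on both boundaries. This is the Stokes flow with prescribed normal velocity and no shear stress on $\Gamma$. Define
$$\langle\cN v,\tilde v\rangle=\cB(\Psi^v,\Psi^{\tilde v}),\qquad\cM v=m(\vt)\,\cN v,\qquad m(\theta)=\frac{N(\theta)}{\sin^2\theta}.$$
The weight $m$ is the reciprocal of the wedge friction of Section 2. We denote by $\delta$ the derivative with respect to $\vt$ in a direction $\delta\vt$ with $\|\delta\vt\|_\omega<\infty$.

\begin{theorem}\label{thm1}
There is $\eta_0>0$, independent of $\lambda$, such that the following holds under (\ref{hyp}) with $\eta\le\eta_0$.

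\noindent(i) For each $v\in\cQ$, problem (\ref{linear}) has a unique solution. The operators $\cN,\cM:\cQ\to\cQ^*$ have norm at most $C$, and
$$\langle\cN v,v\rangle\ge c\|v\|_\cQ^2,\qquad\langle\cM v,v\rangle\ge c\|v\|_\cQ^2,\qquad\|\delta\cM\|_{\cQ\to\cQ^*}\le C\|\delta\vt\|_\omega .$$
(ii) Let $v=\xi_U+r$ with $[r]_{1,s}\le Re^{-\gamma|s|}$, and put $\sm=(R+|U|)\omega_0+\eta|U|\omega$. Then
\begin{gather}
[\cM v-\chi\xi_U]_{-2,s}\le C\sm(s),\label{lin1}\\
\|(\delta\cM)v\|_{\cQ^*}\le C\Big\|\omega^{-1/2}\Big(|U|\,\omega\,|\delta\vt'|_s+\sm\,\big(|\delta\vt|_{1,s}+|\delta a|\big)\Big)\Big\|_{L^2}.\label{lin2}
\end{gather}
\end{theorem}

The leading term $\chi\xi_U$ in (\ref{lin1}) does not depend on $\vt$. For this reason (\ref{lin2}) contains no term $|U|\omega|\delta\vt|_s$, which would not be small.

\section{Proof of Theorem \ref{thm1}}
\subsection{Weak solutions}
On $S=\R\times(0,1)$ define the extension
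$$\sE f(s,y)=\int f(s+(1-y)\tau)\zeta(\tau)\,d\tau .$$
It preserves constants, maps $W^{2-1/q,q}$ into $W^{2,q}$ locally, and is smoothing for $y<1$. Let $\Theta=\sE\vt$, and flatten the domain by $\varphi=y\Theta(s,y)$. Then $\cL$ becomes an operator
$$\cL_\Theta\Psi=c_2\nabla^2\Psi+(c_1\nabla^2\Theta+c_0)\nabla\Psi-(\Psi,0),$$
where the $c_j$ are smooth functions of $(y,\Theta,\nabla\Theta)$. Let $Q_s=(s-2,s+2)\times(0,1)$. For $q=4/3,2,4$, the operator $\cL_\Theta:W^{2,q}(Q_s)\to L^q(Q_s)$ depends smoothly on $\Theta\in W^{2,4}(Q_s)$. In particular it is within $C\eta$ of the operator $\cL_\theta$ for the constant angle $\theta=\vt(s)$.

For $\Psi$ vanishing at $y=0$, set
\begin{align*}
\|\Psi\|_s&=\|\Psi\|_{H^2(Q_s)}+e^{(L-|s|)/2}\|\Psi_y(\cdot,0)\|_{L^2(s-2,s+2)},\\
\|\Psi\|_s^+&=\|\Psi\|_s+\|\Psi\|_{W^{2,4}(Q_s\cap\{y>1/2\})}.
\end{align*}
Let $X$ be the space of such $\Psi$ which also vanish at $y=1$ and have $\|\Psi\|_X^2=\int\|\Psi\|_s^2\,ds<\infty$.

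If $\cL\Psi=0$, then $u$ is a rigid motion. If also $\Psi=0$ on the wall, then $\Psi$ is a multiple of $\sin\varphi$. By Korn's inequality and compactness, $\|\Psi\|_{H^2(Q_s)}\le C\|\cL_\theta\Psi\|_{L^2(Q_s)}$ for $\theta\in I'$ and all $\Psi$ with mean zero which vanish at $y=0$. This persists for $\cL_\Theta$. Hence, for every $\Psi$ vanishing at $y=0$,
\begin{equation}\label{korn}
\inf_{\alpha\in\R}\|\Psi-\alpha\sin\varphi\|_{H^2(Q_s)}\le C\|\cL_\Theta\Psi\|_{L^2(Q_s)}.
\end{equation}
If $\Psi$ vanishes at $y=1$, the optimal $\alpha$ obeys the same bound, so $\cB$ is coercive on $X$. If $\Psi$ has trace $v\sin\vt$, then (\ref{korn}) controls $|v'|_s$, and for $|s|\le L$ the wall term controls $\alpha$. Therefore
\begin{equation}\label{lower}
\|v\|_\cQ^2\le C\,\cB(\Psi,\Psi).
\end{equation}

Let $h(\varphi,\theta)$ be the wedge flow of \cite{HS}, defined by
$$h_{\varphi\varphi}+h=\frac{\sin\theta}{N(\theta)}\sin(\theta-\varphi),\qquad h(0,\theta)=h_\varphi(0,\theta)=0 .$$
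Since $\int_0^\theta\sin^2\varphi\,d\varphi=N(\theta)$, we have $h(\theta,\theta)=\sin\theta$. Define the lifting
$$\sR v=\big(\chi\,h(y\Theta,\Theta)+(1-\chi)\sin(y\Theta)\big)\,\sE v .$$
It has trace $v\sin\vt$. Its wall term vanishes for $|s|\le L$. For $|s|\ge L+1$, the function $\cL_\Theta\sR v$ involves only derivatives of $\sE v$. Hence $\cB(\sR v,\sR v)\le C\|v\|_\cQ^2$. The Lax--Milgram lemma gives $\Psi^v=\sR v+\Psi_0$ with $\|\Psi_0\|_X\le C\|v\|_\cQ$, and so
\begin{equation}\label{size}
\big\|\omega^{1/2}\|\Psi^v\|_s\big\|_{L^2}\le C\|v\|_\cQ .
\end{equation}
Together with (\ref{lower}), this proves the assertions about $\cN$. The operator $\cM$ is bounded by Lemma \ref{spaces}(i).

Note that $\langle\cN v,\tilde v\rangle=\cB(\Psi^v,\tilde\Psi)$ for every $\tilde\Psi$ of finite dissipation with trace $\tilde v\sin\vt$. Thus $\langle\cM v,v\rangle=\cB(\Psi^v,m(\Theta)\Psi^v)$. The commutator of $\cL_\Theta$ with $m(\Theta)$ maps $H^2(Q_s)$ to $L^2(Q_s)$ with norm at most $C\eta\omega$. By (\ref{size}),
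$$\langle\cM v,v\rangle\ge c\,\cB(\Psi^v,\Psi^v)-C\eta\|v\|_\cQ^2\ge c\|v\|_\cQ^2 .$$

Finally, the form $\cB(\sR v+\Psi_0,\sR\tilde v+\tilde\Psi_0)$ on $\cQ\times X$ depends smoothly on $\vt$ in the norm $\|\cdot\|_\omega$, with uniform bounds. Here we use again that, for $|s|\ge L+1$, the bulk term sees only derivatives of $\sE v$. The same holds for multiplication by $m(\vt)$ on $\cQ$. This gives the bound on $\delta\cM$ and proves (i).

\subsection{Regularity of weak solutions}
We say that a functional $F$ has {\it size} $\sm$ if two bounds hold for every $s$ and all $\tilde\Psi$ supported in $\overline{Q_s}$. First, $|F(\tilde\Psi)|\le\sm(s)\|\tilde\Psi\|_s$. Second, $|F(\tilde\Psi)|\le\sm(s)\|\tilde\Psi\|_{W^{2,4/3}}$ if $\tilde\Psi$ vanishes for $y<1/4$.

\begin{lemma}\label{reg}
There is $\gamma\in(0,1/4]$, depending only on $I'$, with the following property. Suppose that $\sm(s')\le e^{\gamma|s-s'|}\sm(s)$ for all $s,s'$. If $\Psi\in X$ and $\cB(\Psi,\cdot)$ has size $\sm$ on $X$, then $\|\Psi\|_s^+\le C\sm(s)$.
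\end{lemma}
\begin{proof}
Let $g(s')=\exp(-2\gamma\sqrt{1+(s'-s)^2})$. Commuting with $g$ leaves the wall term unchanged, so
$$\cB(\Psi,g^2\Psi)=\cB(g\Psi,g\Psi)+O(\gamma)\|g\Psi\|_X^2 .$$
For small $\gamma$, coercivity gives $\|\Psi\|_s\le C\|g\Psi\|_X\le C\|g\sm\|_{L^2}\le C\sm(s)$.

For the $W^{2,4}$ bound, consider first a constant angle $\theta$ and no wall term, on functions which vanish at $\varphi=0$ and $\varphi=\theta$. After odd reflection, $\cB$ is the form of the Fourier multiplier
$$(\tau^2-l^2+1)^2+4\tau^2l^2=\big(\tau^2+(l-1)^2\big)\big(\tau^2+(l+1)^2\big),$$
where $\tau\in\R$ and $l\in\frac\pi\theta\mathbb Z\setminus\{0\}$. Since $\pi/\theta>1$, the Marcinkiewicz theorem shows that it is an isomorphism from $W^{2,q}\cap W_0^{1,q}$ onto the dual of $W^{2,q'}\cap W_0^{1,q'}$. By a Neumann series, this remains true for $q=2$ and $q=4$, with the same inverse, if $\theta$ is changed near $Q_s$ into $\Theta$.

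Multiply $\Psi$ by a cutoff which equals one on $Q_s\cap\{y>1/2\}$ and is supported nearby, in $\{y>1/4\}$. The product solves this modified problem. The commutator of $\cL_\Theta$ with the cutoff maps $H^2$ to $L^4$ and $W^{2,4/3}$ to $L^2$. So the right-hand side is bounded on $W^{2,4/3}$ by $C\sm(s)$, and the lemma follows.
\end{proof}

We also need to vary the domain. For $y>1/2$, H\"older's inequality and the local inclusions $H^1\subset L^4$ and $W^{1,4}\subset L^\infty$ give
$$\|\delta\cL_\Theta\Psi\|_{L^2}\le C\|\delta\Theta\|_{H^2}\|\Psi\|_{W^{2,4}},\qquad
\|\delta\cL_\Theta\tilde\Psi\|_{L^{4/3}}\le C\|\delta\Theta\|_{H^2}\|\tilde\Psi\|_{H^2}.$$
For $y\le1/2$, all derivatives of $\delta\Theta$ are bounded by $C|\delta\vt|_{1,s}$. Since $H^2$ is an algebra, we obtain
\begin{equation}\label{shape}
\begin{gathered}
|(\delta\cB)(\Psi,\tilde\Psi)|\le C\int\big(|\delta\vt|_{1,s}+|\delta a|\big)\|\Psi\|_s^+\|\tilde\Psi\|_s\,ds,\\
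\|(\delta\sR)v\|_s\le C|\delta\vt|_{1,s}|v|_{1,s}.
\end{gathered}
\end{equation}

\subsection{The residual of the wedge flow}
Define
$$\cR(\tilde\Psi)=\cB(\sR\xi_U,\tilde\Psi)-\int_\R\frac{\chi\,\xi_U}{G'(\vt)}\,\tilde\Psi(s,1)\,ds .$$

\begin{lemma}\label{residual}
$\cR$ has size $C|U|(\omega_0+\eta\omega)$, and for $\tilde\Psi$ supported in $\overline{Q_s}$,
$$|(\delta\cR)(\tilde\Psi)|\le C|U|\Big(\omega|\delta\vt'|_s+(\omega_0+\eta\omega)\big(|\delta\vt|_{1,s}+|\delta a|\big)\Big)\|\tilde\Psi\|_s .$$
\end{lemma}
\begin{proof}
For $||s|-L|\le5$ we have $\omega_0\ge c$, and both claims follow from boundedness and (\ref{shape}). For $|s|\ge L+5$ the bulk term involves only derivatives of $\xi_U$, which are $O(|U|e^{-2|s|})$. The wall term is bounded by $C|U|e^{(L-|s|)/2}\|\tilde\Psi\|_s$. Both are bounded by $C|U|\omega_0$, and the same holds for their variations.

Let $|s|\le L-5$. There is now no wall term. Up to an error $O(|U|e^{-2|s|})$ in both claims, we may replace $\xi_U$ by a constant $\xi$. If $\vt\equiv\theta$ near $s$, two integrations by parts in $\varphi$ give
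$$\cB(\xi h,\tilde\Psi)=\xi\int\Big(\frac{\sin\theta}{N(\theta)}\,\tilde\Psi(s,\theta)-\frac{\sin^2\theta}{N(\theta)}\,\tilde\Psi_\varphi(s,0)\Big)ds .$$
The first term cancels in $\cR$. The second, and its derivative in $\theta$, have size $C|U|e^{-(L-|s|)/2}\le C|U|\omega_0$.

As a functional on $W^{2,4/3}(Q_s)$, $\cR$ depends smoothly on $\vt$ in the norm $[\cdot]_{1,s}$, and $\vt$ is within $C\eta$ of a constant. Hence $\cR$, and its derivative in the direction $\delta\vt=1$, both have size $C|U|(\omega_0+\eta)$ there. A general $\delta\vt$ is the sum of its local mean and a function with $|\cdot|_{1,s}$-norm at most $C|\delta\vt'|_s$. For the latter we use (\ref{shape}).
\end{proof}

\subsection{Proof of (\ref{lin1}) and (\ref{lin2})}
Write $\Psi^v=\sR\xi_U+\Psi_1$, with $\Psi_1=\sR r+\Psi_0$ and $\Psi_0\in X$. On $X$ we have $\cB(\Psi_0,\cdot)=-\cR-\cB(\sR r,\cdot)$. Lemmas \ref{reg} and \ref{residual} give $\|\Psi_1\|_s^+\le C\sm$. Since $m\sin\vt=G'(\vt)$, every $\tilde\Psi$ with trace $G'(\vt)\tilde v$ satisfies
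\begin{equation}\label{split}
\langle\cM v,\tilde v\rangle=\int\chi\xi_U\tilde v\,ds+\cR(\tilde\Psi)+\cB(\Psi_1,\tilde\Psi).
\end{equation}
For $\tilde v$ supported near $s$, choose an extension supported in $\{y>1/2\}$ with $\|\tilde\Psi\|_{W^{2,4/3}}\le C\|\tilde v\|_{W^{5/4,4/3}}$. This proves (\ref{lin1}).

For (\ref{lin2}), take $\tilde\Psi=\sR(m\tilde v)+\tilde\Psi_0$, where $\tilde\Psi_0\in X$ does not vary and is chosen so that $\tilde\Psi=\Psi^{m\tilde v}$ at the given shape. Differentiate (\ref{split}). The first term is constant, and $\cB(\delta\Psi_0,\tilde\Psi)=0$. What remains is
$$(\delta\cR)(\tilde\Psi)+\cR(\delta\tilde\Psi)+(\delta\cB)(\Psi_1,\tilde\Psi)+\cB((\delta\sR)r,\tilde\Psi)+\cB(\Psi_1,\delta\tilde\Psi).$$
We have $\|\delta\tilde\Psi\|_s\le C|\delta\vt|_{1,s}|\tilde v|_{1,s}$. By Lemma \ref{residual} and (\ref{shape}), the sum is at most
$$C\int\Big(|U|\omega|\delta\vt'|_s+\sm\big(|\delta\vt|_{1,s}+|\delta a|\big)\Big)\big(\|\tilde\Psi\|_s+|\tilde v|_{1,s}\big)\,ds .$$
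Now (\ref{size}) and Lemma \ref{spaces}(i) give (\ref{lin2}). \qed

\section{The fixed-point scheme for the nonlinear problem}
We take $Y=G(\vt)$ as the unknown. Equation (\ref{bip.a}) says that $\Psi=\Psi^v$ and $\cN v=-(w-w'')\sin\vt$. After multiplication by $m$, problem (\ref{bip}) becomes
\begin{subequations}\label{sys}
\begin{gather}
Y_t=\cK[Y](v,U),\label{sys.a}\\
\cM[Y]v+\Lambda Y+\cC(Y)=0,\qquad U_\pm=\Phi(Y_\pm).\label{sys.b}
\end{gather}
\end{subequations}
Here $\Phi$ is smooth, $\Phi(0)=0$ and $\Phi'>0$; we put $\nu=\Phi'(0)$. The capillary remainder is $\cC(Y)=G'(\vt)(w-w'')-\Lambda Y$. Since $w=Y'/\sqrt{G'(\vt)^2+Y'^2}$, it has the form
\begin{equation}\label{cap}
\cC=c_1Y'^2+c_2Y'Y''+\big(c_3Y'^2+c_4Y'Y''\big)',
\end{equation}
with smooth functions $c_j(Y,Y')$. The kinematic operator is $G'(\vt)/a$ times the right-hand side of (\ref{bip.b}), that is,
$$a\cK=N(\vt)(r\sinh s-Jr')-Y'r(1+\cosh s\cos\vt)-\bar UG'(\vt)k .$$
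Because $(r\sinh s-Jr')'=J(r-r'')-r\cos\vt+\vt'r'\sin\vt$, we find
\begin{equation}\label{kin}
n\,\cK'=r-r''+\cT,\qquad n=\frac{a}{N(\vt)J}.
\end{equation}
Up to coefficients which are smooth functions of $(s,Y)$ with bounded derivatives, $\cT$ is a sum of the terms
$$r\sech s,\quad\bar U\sech s,\quad Y'r',\quad\text{and}\quad(Y',\,Y'^2\text{ or }Y'')\cdot(r\text{ or }\bar U\sech s).$$

Let $\cZ=\cV\times\cQ\times\R^2$, with elements $Z=(Y,v,U)$; we always write $r=v-\xi_U$. By Lemma \ref{spaces}(iv), $\|r\|_\cQ\le C\sqrt L\,\|Z\|_\cZ$. Set
$$\ve_1=L^{-19/20},\qquad\ve_2=L^{-9/10},\qquad\ve_3=L^{-7/10}.$$

\begin{definition}[The convex subset]
For $\theta\in I$ let $Y_*=G(\theta)\,\zeta*(1-|\cdot|/L)_+$. We denote by $\cS_\theta$ the set of $Z\in\cZ$ such that, for all $s$,
$$|U|\le\ve_1,\quad[r]_{1,s}\le\ve_1e^{-\gamma|s|},\quad[Y']_s\le\ve_2\,\omega(s),\quad|Y(s)-Y_*(s)|\le\ve_3 .$$
\end{definition}

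This set is closed and convex. Its shapes satisfy (\ref{hyp}) with $\eta=C\ve_2$, and $Y_*$ does so with $\eta=C/L$. A star will mark objects evaluated at $Y_*$. We give $\cH$ the inner product
$$(Y,\tilde Y)_*=\int n_*Y'\tilde Y'\,ds+\int\zeta Y\,ds\int\zeta\tilde Y\,ds,$$
whose norm is uniformly equivalent to $\|\cdot\|_\cH$, and use it to embed $\cH$ in $\cV^*$. The same formula, for $\tilde Y'\in C_c^\infty$, identifies $\cK$ with a functional on $\cV$.

We rewrite (\ref{sys}) as
\begin{equation}\label{frozen}
Y_t=\cK_*(v,U)+F_1,\qquad\cM_*v+\Lambda Y=F_2,\qquad U_\pm=\nu Y_\pm+F_3^\pm,
\end{equation}
where
$$F_1=(\cK[Y]-\cK_*)(v,U),\quad F_2=(\cM_*-\cM[Y])v-\cC(Y),\quad F_3^\pm=\Phi(Y_\pm)-\nu Y_\pm .$$

\begin{lemma}\label{lip}
The map $F=(F_1,F_2,F_3):\cS_\theta\to\cV^*\times\cQ^*\times\R^2$ has Lipschitz constant at most $CL^{-1/5}$ with respect to $\|\cdot\|_\cZ$. Moreover,
\begin{equation}\label{kin2}
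\begin{split}
(\cK_*(v,U),\tilde Y)_*={}&\langle\Lambda\tilde Y,v\rangle-\sum_\pm U_\pm\tilde Y_\pm\\
&+O\Big((\|v\|_\cQ+|U|)\big(\|\tilde Y\|_\cH+L^{-1/2}\|\tilde Y\|_\cV\big)\Big),
\end{split}
\end{equation}
and for $Z\in\cS_\theta$,
\begin{equation}\label{kin3}
\|\cK[Y](v,U)\|_{\cV^*}\le C(\|r\|_\cQ+|U|).
\end{equation}
\end{lemma}
\begin{proof}
Test (\ref{kin}) at $Y_*$ with $\tilde Y'$. The term $r-r''$ gives $\langle\Lambda\tilde Y,r\rangle$. The first two terms of $\cT$, and the part of the inner product containing $\zeta$, are bounded by
$$C\big(\|r\sqrt{\sech s}\|_{L^2}+|U|\big)\|\tilde Y\|_\cH .$$
By (\ref{prod}), the other terms are bounded by $CL^{-1}(\|r\|_\cQ+|U|)\|\tilde Y\|_\cV$. With Lemma \ref{spaces}(iv) this proves (\ref{kin2}), and also (\ref{kin3}) at $Y_*$.

For a shape in $\cS_\theta$, the ratio $\varrho=n_*/n$ satisfies $\|\varrho-1\|_\omega\le C\ve_3$, and
$$n_*(\cK-\cK_*)'=(\varrho-1)(r-r'')+\varrho\cT-\cT_* .$$
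Hence, by Lemma \ref{spaces} and (\ref{prod}), for all $(v,U)$,
\begin{equation}\label{kin4}
\|(\cK[Y]-\cK_*)(v,U)\|_{\cV^*}\le C\ve_3(\|r\|_\cQ+|U|)\le C\ve_3\sqrt L\,(\|v\|_\cQ+|U|).
\end{equation}
This completes the proof of (\ref{kin3}).

By convexity, it remains to bound the derivative of $F$ along a segment in $\cS_\theta$, with direction $\delta Z$ normalized by $\|\delta Z\|_\cZ=1$. Then $|\delta a|\le C$ and $|\delta Y|_{1,s}\le C(1+|s|)^{1/2}$. We use
$$\|\omega^{-1/2}\omega_0(1+|s|)^{1/2}\|_{L^2}\le C\sqrt L,\qquad\|\omega^{1/2}(1+|s|)^{1/2}\|_{L^2}\le CL .$$

{\bf 1. Estimate of $F_1$.} The variation in $(v,U)$ is at most $C\ve_3\sqrt L=CL^{-1/5}$, by (\ref{kin4}). Each term of (\ref{kin}) contains $r$, a derivative of $r$, or $\bar U\sech s$. By (\ref{prod}), the variation in $Y$ of $n_*\cK'$ has $|\cdot|_{-1,s}$-norm at most $C\ve_1e^{-\gamma|s|}(1+|s|)^{1/2}$. It contributes $C\ve_1$, as does the part containing $\zeta$.

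{\bf 2. Estimate of $F_2$.} Theorem \ref{thm1}(i) gives $\|\cM_*-\cM[Y]\|\le C\ve_3$. We have $|\delta\vt'|_s\le C|\delta Y'|_s+C\ve_2\omega|\delta Y|_s$, so (\ref{lin2}) gives
$$\|(\delta\cM)v\|_{\cQ^*}\le C(\ve_1\sqrt L+\ve_1\ve_2L).$$
By (\ref{cap}) and (\ref{prod}),
$$|\delta\cC|_{-2,s}\le C\ve_2\omega|\delta Y'|_s+C\ve_2^2\omega|\delta Y|_s,$$
whence $\|\delta\cC\|_{\cQ^*}\le C(\ve_2+\ve_2^2L)$.

{\bf 3. Estimate of $F_3$.} Since $|Y_\pm|\le\ve_3$, we have $|\delta F_3|\le C\ve_3$.

All these bounds are at most $CL^{-1/5}$.
\end{proof}

Let $\Pi$ be the nearest-point projection of the Hilbert space $\cZ$ onto $\cS_\theta$. It is $1$-Lipschitz. We replace $F(Z)$ by $F(\Pi Z)$ in (\ref{frozen}). For each $Y\in\cV$, the last two equations then determine $(v,U)$ uniquely, by Theorem \ref{thm1}(i) and the contraction principle. Call the resulting triple $Z(Y)$, and define $\cA:\cV\to\cV^*$ by
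$$\cA Y=-\cK_*(v,U)-F_1(\Pi Z(Y)).$$

\begin{lemma}\label{monotone}
The maps $Z(\cdot)$ and $\cA$ have Lipschitz constant at most $C$, and
\begin{equation}\label{garding}
(\cA Y_1-\cA Y_2,Y_1-Y_2)_*\ge c\|Y_1-Y_2\|_\cV^2-C_0\|Y_1-Y_2\|_*^2 ,
\end{equation}
with $C_0$ independent of $\lambda$ and $\theta$.
\end{lemma}
\begin{proof}
Let $Y,v,U,F$ denote differences. The last two equations of (\ref{frozen}) and Lemma \ref{lip} give $\|v\|_\cQ+|U|\le C\|Y\|_\cV$ and $\|F\|\le CL^{-1/5}\|Y\|_\cV$. The Lipschitz bounds follow. Lemma \ref{spaces}(iii) gives, conversely,
$$\|Y\|_\cV\le C(\|v\|_\cQ+|U|+\|Y\|_\cH).$$
By (\ref{kin2}), the left-hand side of (\ref{garding}) is at least
$$\langle\cM_*v,v\rangle+\nu^{-1}|U|^2-C\|Y\|_\cV\|Y\|_\cH-CL^{-1/5}\|Y\|_\cV^2 .$$
Coercivity of $\cM_*$ and Young's inequality finish the proof.
\end{proof}

We next show that the truncation is inactive on slowly moving shapes. We use the following observation. Suppose that $Y$ is the shape of an element of $\cS_\theta$, that $v\in\cQ$, and that $\cK[Y](v,U)=f+f_1$ with $f\in\cH$ and $[f_1]_s\le\alpha e^{(1-\gamma)|s|}$. Then
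\begin{equation}\label{rbound}
[r]_{1,s}\le C(\|f\|_\cH+|U|+\alpha)\,e^{-\gamma|s|}.
\end{equation}
Indeed $[f]_s\le Ce^{|s|/2}\|f\|_\cH$. The form of (\ref{bip.b}) therefore bounds $[(J^{-1}r\sin\vt)']_s$ by $e^{-|s|}$ times the right-hand side of (\ref{rbound}). Since $r\in\cQ$, the function $J^{-1}r$ tends to zero at $\pm\infty$, and we integrate from there.

\begin{lemma}\label{inactive}
Let $A\ge1$ and $L\ge L_0(A)$. Suppose that $Y\in\cV$ satisfies
\begin{equation}\label{slow}
\|\cA Y\|_\cH\le A/L,\qquad|Y(0)-G(\theta)|\le A/L .
\end{equation}
Then $Z(Y)\in\cS_\theta$. Hence (\ref{sys.b}) holds and $\cK[Y](v,U)=-\cA Y$. Moreover,
\begin{gather}
|U|\le\frac CL,\qquad[r]_{1,s}\le\frac{CA}Le^{-\gamma|s|},\qquad[Y']_s\le\frac{CA}L\,\omega(s),\label{sharp1}\\
|LU_\pm-Y(0)|+\big|Y(s)-Y(0)(1-|s|/L)_+\big|\le\frac{CA^2}L .\label{sharp2}
\end{gather}
\end{lemma}
\begin{proof}
The forcing $F$ is evaluated at $\Pi Z(Y)\in\cS_\theta$. So $[F_1]_s\le C\ve_1\ve_3e^{(1-\gamma)|s|}$, and (\ref{rbound}) at $Y_*$ gives
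\begin{equation}\label{r2}
[r]_{1,s}\le C(A/L+|U|+\ve_1\ve_3)\,e^{-\gamma|s|}.
\end{equation}
Apply (\ref{lin1}) to the two terms of $F_2$ which contain $\cM$; their leading parts cancel. With (\ref{cap}) we get $[F_2]_{-2,s}\le C(\ve_1\omega_0+\ve_2^2\omega)$. Applying (\ref{lin1}) also to $\cM_*v$, we see that Lemma \ref{integrate} holds with
$$\alpha=C(\ve_1+|U|),\qquad\alpha'=C(|U|/L+\ve_2^2).$$
Its hypothesis on $Y_\pm$ is satisfied because $|F_3|\le C\ve_3^2\le\ve_1$. The error in that lemma is $C(|U|+L^{-4/5})$. Thus $L|U|\le C+C|U|$, and so $|U|\le C/L$. It follows that
$$[Y']_s\le C\ve_1\omega,\qquad|Y-Y_*|\le CL^{-4/5}.$$
Together with (\ref{r2}), this shows that $Z(Y)\in\cS_\theta$, and proves the first two bounds in (\ref{sharp1}).

Now (\ref{sys.b}) holds, and $|Y_\pm|\le C|U|$. By (\ref{lin1}) and (\ref{cap}), Lemma \ref{integrate} applies with $\alpha=CA/L$ and $\alpha'=C\ve_2^2$. This gives the third bound in (\ref{sharp1}). Hence (\ref{hyp}) holds with $\eta=CA/L$, and we may repeat the argument with $\alpha'=CA^2/L^2$. This proves (\ref{sharp2}).
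\end{proof}

\begin{proposition}\label{step}
Let $Y^0\in\cV$ satisfy (\ref{slow}), with $L\ge L_0(A)$. Then (\ref{sys}) has a unique solution on $[0,1]$ with values in $\cS_\theta$ and $Y|_{t=0}=Y^0$. It satisfies $Y_t\in L^2(0,1;\cV)$. At every time, $\|Y_t\|_\cH\le CA/L$ and (\ref{sharp1}), (\ref{sharp2}) hold. Moreover,
\begin{equation}\label{smoothing}
\|Y_t(1)\|_\cH^2\le C\int_0^1\big(\|r\|_\cQ^2+|U|^2\big)\,dt .
\end{equation}
Here $Y_t$ denotes the right derivative.
\end{proposition}
\begin{proof}
By Lemma \ref{monotone}, $\cA+C_0$ is Lipschitz and strongly monotone from $\cV$ to $\cV^*$. Its part in $\cH$ is therefore maximal monotone. By \cite[Chapter III]{Br}, the equation $Y_t+\cA Y=0$ has a unique Lipschitz solution $Y:[0,\infty)\to\cH$ starting from $Y^0$. This solution is right-differentiable at every $t$, with $Y_t=-\cA Y$ and $\|\cA Y(t)\|_*\le e^{C_0t}\|\cA Y^0\|_*$.

Since $|f(0)|\le C\|f\|_\cH$, condition (\ref{slow}) holds on $[0,1]$ with $CA$ in place of $A$. Lemma \ref{inactive} shows that we have solved (\ref{sys}), with the stated bounds. Conversely, every solution of (\ref{sys}) with values in $\cS_\theta$ solves $Y_t+\cA Y=0$, which gives uniqueness.

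The difference quotient $y=(Y(\cdot+\tau)-Y)/\tau$ satisfies
$$\frac d{dt}\|y\|_*^2+2c\|y\|_\cV^2\le2C_0\|y\|_*^2 .$$
This gives $Y_t\in L^2(0,1;\cV)$. Multiply by $t^2$, and use
$$Ct\|y\|_*^2\le ct^2\|y\|_\cV^2+C\|y\|_{\cV^*}^2 .$$
We obtain $\|y(1)\|_*^2\le C\int_0^1\|y\|_{\cV^*}^2\,dt$. Letting $\tau\downarrow0$ and using (\ref{kin3}) proves (\ref{smoothing}).
\end{proof}

\section{Proof of the main theorem}
\subsection{Prepared data}\label{data}
Take $\theta=\theta_0$ and $\hat U_\pm=G(\theta_0)/L$. The triple $\hat Z=(Y_*,\xi_{\hat U},\hat U)$ lies in $\cS_{\theta_0}$. By (\ref{lin1}) and (\ref{cap}),
$$[\cM_*\xi_{\hat U}+\Lambda Y_*+\cC(Y_*)]_{-2,s}\le C(\omega_0/L+\omega/L^2).$$
So $\hat Z$ solves (\ref{sys.b}) up to an error of norm $C/L$ in $\cQ^*\times\R^2$, and the contraction which defines $Z(\cdot)$ gives $\|Z(Y_*)-\hat Z\|_\cZ\le C/L$. Since $r=0$ for $\hat Z$, Lemma \ref{lip} yields $\|\cA Y_*\|_{\cV^*}\le C/L$.

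For $\|f\|_\cH\le1/L$, strong monotonicity provides a unique solution of
$$\cA Y+C_0(Y-Y_*)=f,$$
and $\|Y-Y_*\|_\cV\le C/L$. Thus (\ref{slow}) holds with $A=C$. By Lemma \ref{inactive}, $G^{-1}(Y)$ is $K_0$-prepared, for some $K_0$ independent of $\lambda$. Different $f$ give different shapes.

\subsection{Existence}
Let $\vt_0$ be $K$-prepared. By Theorem \ref{thm1}(i), it determines $(v,U)$ through (\ref{sys.b}), and $|U|\le CK/L$. By (\ref{rbound}), this triple lies in $\cS_{\theta_0}$. Hence (\ref{slow}) holds initially with $\theta=\theta_0$ and any $A\ge CK$.

We show by induction that, for a suitable $A=A(K)$, condition (\ref{slow}) holds at every integer time $j\ge1$, with $\theta=\vt(j,0)\in I$. Suppose that it holds up to time $j$. Proposition \ref{step} continues the solution to $[0,j+1]$, and (\ref{sharp1}), (\ref{sharp2}) hold on this whole interval.

{\bf 1. The apparent angle.} Define $\theta_c(t)$ by $\sa(\theta_c)=a$, that is, $\sA(\theta_c)=\sA(\vt)$. Then $\vt-\theta_c$ has mean zero for a weight comparable to $\sech^2s$. Hence
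\begin{equation}\label{poincare}
\|\vt-\theta_c\|_\cH^2\le C\int\vt'^2\sech s\,ds\le CA^2/L^2 .
\end{equation}
In particular $|\vt(t,0)-\theta_c|\le CA/L$. Since $\dot a=\bar U$, (\ref{sharp2}) gives
$$L\,\frac d{dt}\sa(\theta_c)=G(\theta_c)+O(A^2/L).$$
The function $G\circ\sa^{-1}$ has derivative at most $-c$. Comparison with (\ref{ode}) therefore gives
\begin{equation}\label{compare}
|\theta_c(t)-\bar\theta(t/L)|\le CA^2/L,
\end{equation}
with a constant independent of $j$. Thus $\vt(j+1,0)\in I$.

{\bf 2. The excess length.} Let $\cF=\sP(\vt)-\sP(\theta_c)$. A circular arc has the least length among curves with given endpoints and area, so $\cF\ge0$. By (\ref{curv}), $\theta_c$ is a critical point of $\sP-\sin\theta_c\,\sA$. Taylor's formula and (\ref{poincare}) give $\cF\le C\int\vt'^2\sech s\,ds$. In particular $\cF(0)\le CK^2/L^2$.

From (\ref{sys.b}),
$$Y'=-(1-\partial_s^2)^{-1}\big(\cM r+\cM\xi_U+\cC(Y)\big).$$
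The first term has $L^2$ norm at most $C\|r\|_\cQ$. The others are bounded pointwise by $C/L$. Hence
\begin{equation}\label{F1}
\cF\le C\|r\|_\cQ^2+C/L^2 .
\end{equation}
Next, $\dot\cF=(d\sP-\sin\theta_c\,d\sA)\,\vt_t$. We apply (\ref{var}), with $U=0$, to the first term of (\ref{bip.b}) and obtain
$$a\dot\cF=\int(w-w'')\,r\sin\vt\,ds-\bar U\,(d\sP-\sin\theta_c\,d\sA)\,k .$$
The factor which multiplies $\bar U$ equals
$$\int\Big(J^{-1}wk'+J^{-2}\big(\sqrt{1+\vt'^2}\,\sin\vt-\sin\theta_c\big)k\Big)ds .$$
It is $O(A/L)$, by (\ref{sharp1}) and (\ref{poincare}). The first integral in $a\dot\cF$ equals $-\langle\cN r,r\rangle-\langle\cN\xi_U,r\rangle$, and (\ref{lin1}) gives
$$|\langle\cN\xi_U,r\rangle|\le C|U|\int[r]_{1,s}\,ds\le CA/L^2 .$$
Here it matters that the bound $|U|\le C/L$ does not involve $A$. With (\ref{F1}) we conclude that
$$\dot\cF+c\cF+c\|r\|_\cQ^2\le CA/L^2 .$$
Therefore
$$\cF(t)+\int_j^{j+1}\|r\|_\cQ^2\,dt'\le C(K^2+A)/L^2\qquad(0\le t\le j+1).$$

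{\bf 3. End of the induction.} By (\ref{smoothing}),
$$\|Y_t(j+1)\|_\cH^2\le C(K^2+A)/L^2 .$$
We fix $A\ge CK$ so large that $C(K^2+A)\le A^2$, and then take $L$ large. By (\ref{sharp1}) and (\ref{sharp2}), the triple at time $j+1$ lies in $\cS_\theta$ for $\theta=\vt(j+1,0)$. For this new reference angle, $\cA Y=-\cK[Y](v,U)=-Y_t$, so (\ref{slow}) holds at time $j+1$.

The solution is thus global. The bounds (\ref{m1})--(\ref{m3}) follow from (\ref{sharp1}), (\ref{sharp2}) and (\ref{compare}).

\subsection{Uniqueness}
Consider any solution which satisfies (\ref{m1})--(\ref{m3}). By (\ref{rbound}), it takes values in $\cS_{\bar\theta(j/L)}$ for $t\in[j,j+1]$. It therefore solves the corresponding equation $Y_t+\cA Y=0$. By (\ref{garding}) and induction on $j$, it is the solution constructed above.

\subsection{Convergence}
By (\ref{var}), the energy law (\ref{energy}) holds in the form
$$\dot E=-D,\qquad D=\langle\cN v,v\rangle+\mu|U|^2 .$$
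By (\ref{cap}), $\|\cC(Y)\|_{\cQ^*}\le C\ve_2\|Y'\|_{H^{1/2}}$. Hence (\ref{sys.b}) and Lemma \ref{spaces}(iii) give $\|\Lambda Y\|_{\cQ^*}^2+Y_\pm^2\le CD$. Since $|Y(0)-Y_+|\le C\sqrt L\,\|\Lambda Y\|_{\cQ^*}$, we have
$$\|Y\|_\cV^2\le CLD .$$
Among caps of unit area, the energy has derivative $2(\cos\theta-\cos\theta_e)$ with respect to $a$. Its minimum $E_e$ is thus attained at $\theta_e$. Adding the excess $a\cF$, we get
$$0\le E-E_e\le C\|Y\|_\cH^2\le CLD .$$
Consequently $E-E_e\le Ce^{-ct/L}$ and $\int_t^\infty\|Y\|_\cV^2\le CLe^{-ct/L}$. The proof of Proposition \ref{step} bounds $Y_t$ in $L^2(t,t+1;\cV)$ uniformly in $t$, so $\|Y(t)\|_\cV$ decays exponentially. Finally, $\sup_s|Y|\le C\sqrt L\,\|Y\|_\cV$ and $|\dot x_\pm|\le C\|Y\|_\cV$. This completes the proof of Theorem \ref{main}. \qed

\end{document}
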